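\documentclass[letterpaper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dv}{\mathrm{dvol}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\title[An Obata theorem for the fractional Yamabe problem]{On the uniqueness of metrics of constant fractional $Q$-curvature on Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The hyperbolic cone over a closed Einstein manifold $(M^n,h)$ of positive scalar curvature defines a family of conformally covariant scattering operators $P_{2\gamma}$ on $M$. We prove Obata's theorem for these operators: if $0<\gamma<\min\{2,n/2\}$, then every conformal metric of constant fractional curvature $Q_{2\gamma}$ is Einstein. More generally, if $\Ric_h\geq (n-1)h$ and $(M,h)$ is not the unit sphere, then the critical equation for $P_{2\gamma}$ has only one positive solution. The proof combines a sharp gradient estimate for the Poisson solution with two energy identities.
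\end{abstract}

\maketitle

\section{Introduction}

Scattering theory attaches to a Poincar\'e--Einstein metric a family of conformally covariant operators $P_{2\gamma}$ on its conformal infinity, together with their curvatures $Q_{2\gamma}$; see \cite{GZ,CG,CC}. The \emph{fractional Yamabe problem}, posed for $\gamma\in(0,1)$ by Gonz\'alez and Qing \cite{GoQ}, asks for a conformal metric with constant $Q_{2\gamma}$. Much is known about existence, and about the failure of compactness in high dimensions \cite{GoQ,KMW1,KMW2}. This paper is concerned with uniqueness.

We first recall the local case $\gamma=1$, where $Q_2$ is a multiple of the scalar curvature. For positive conformal classes uniqueness fails in general, and the basic positive result is the following \cite{Ob2}.

\begin{theorem}[Obata]
Let $(M,h)$ be a closed connected Einstein manifold of dimension at least $3$. A conformal metric of constant scalar curvature is Einstein. It is a constant multiple of $h$ unless $(M,h)$ is a round sphere.
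\end{theorem}

Gidas--Spruck \cite{GS} and Bidaut-V\'eron--V\'eron \cite{BV} extended the underlying Liouville theorem to manifolds with a positive lower Ricci bound. V\'etois \cite{Ve} proved the analogue of Obata's theorem for $\gamma=2$; see also Case \cite{Ca}. For $\gamma=\frac12$ the equation is a boundary value problem for harmonic functions, which Escobar \cite{Es} treated on the ball by Obata's method. All these proofs integrate a local tensor identity. For the other non-integer orders the solutions were classified on the round sphere by Chen--Li--Ou \cite{CLO} and Y.~Y.~Li \cite{Li}. Their proofs use moving planes or spheres, and so depend on reflections. To our knowledge, the question has been open for these orders on all positive Einstein manifolds not covered by the round sphere, for example on $\mathbb{CP}^2$ and $S^2\times S^2$.

\medskip

Let $(M^n,h)$ be closed with $\Ric_h=(n-1)h$. Its canonical Poincar\'e--Einstein metric is the hyperbolic cone
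\[
X=(0,\infty)_r\times M,\qquad g=dr^2+\sinh^2 r\, h,
\]
whose vertex is singular unless $M$ is the unit sphere. With the sign convention $\Delta=\tr\nabla^2$, the renormalised scattering operators of $g$ are
\begin{equation}\label{eq.P}
P_{2\gamma}=\frac{\Gamma(B+\frac12+\gamma)}{\Gamma(B+\frac12-\gamma)},\qquad
B=\sqrt{-\Delta_h+\tfrac{(n-1)^2}{4}};
\end{equation}
see Proposition \ref{prop.poisson}. For positive integers $\gamma$ these are the GJMS operators of $h$ \cite{Go,FG}, and on the sphere they are the conformal fractional Laplacians. We normalise the curvatures of a conformal metric $v^{-2}h$ so that they equal $1$ for $v=1$:
\begin{equation}\label{eq.Q}
\begin{gathered}
\bar P_{2\gamma}=\frac{\Gamma(\frac n2-\gamma)}{\Gamma(\frac n2+\gamma)}P_{2\gamma},\qquad
Q_{2\gamma}=v^{\frac n2+\gamma}\,\bar P_{2\gamma}\big(v^{-\frac n2+\gamma}\big),\\
J=v^2-|dv|_h^2+\frac2n\,v\Delta_hv .
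\end{gathered}
\end{equation}
Thus $n(n-1)J$ is the scalar curvature of $v^{-2}h$, and $J=Q_2$ if $n\geq3$. We take \eqref{eq.P} and \eqref{eq.Q} as definitions for all $|\gamma|<\frac n2$, also when $h$ is not Einstein.

Our first result is Obata's theorem for fractional orders.

\begin{theorem}\label{thm.1}
Let $(M^n,h)$ be closed and connected with $n\geq2$ and $\Ric_h\geq(n-1)h$, and let $0<\gamma<\min\{2,\frac n2\}$. Suppose that $v\in C^\infty(M)$ is positive and that $Q_{2\gamma}$ is constant. Then either $v$ is constant, or $(M,h)$ is the unit sphere in $\mathbb R^{n+1}$ and $v$ is the restriction of an affine function. In particular:
\begin{itemize}
\item[(a)] if $\Ric_h=(n-1)h$, every metric conformal to $h$ with constant $Q_{2\gamma}$ is Einstein;
\item[(b)] if $(M,h)$ is not the unit sphere, the only smooth positive solution of
\[
P_{2\gamma}u=u^{\frac{n+2\gamma}{n-2\gamma}}
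\]
is the constant one.
\end{itemize}
\end{theorem}

This covers the whole range $\gamma\in(0,1)$ of the fractional Yamabe problem, as well as the range $\gamma\in(1,2)$ studied in \cite{CC}. Our argument does not apply to $\gamma>2$, and we make no claim there.

Our second result, on which the first depends, compares curvatures of different orders pointwise. All its inequalities are equalities for $v=1$.

\begin{theorem}\label{thm.2}
Let $(M,h)$ and $\gamma\neq1$ be as in Theorem \ref{thm.1}, and let $v\in C^\infty(M)$ be positive with $Q_{2\gamma}\geq1$. Then
\begin{itemize}
\item[(a)] $Q_{2\alpha}\geq1$ for $0<\alpha<\min\{\gamma,1\}$;
\item[(b)] if $\gamma>1$, then $J\geq1$;
\item[(c)] if $\gamma<1$ and $Q_{2\gamma}\equiv1$, then $J\leq1$.
\end{itemize}
\end{theorem}

The method comes from F.~Wang's work \cite{Wa} on asymptotically complex hyperbolic Einstein metrics with K\"ahler potential $\phi$. There the function $I=e^\phi(1-|d\phi|^2)$ is superharmonic, by a computation of S.-Y.~Li and X.~Wang \cite{LW}, and its boundary value is a multiple of the Webster curvature. Positivity of $I$ makes the powers of $e^{-\phi}$ supersolutions, and comparing them with Poisson solutions gives the sign of $Q_{2\gamma}$. In the real case this scheme is due to Lee \cite{Le} and Guillarmou--Qing \cite{GQ}.

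We run the scheme starting from the nonlocal curvature. The potential is built out of the Poisson solution $U$ by writing $U=F(w)$, where $F$ is the radial solution, and we put
\[
I=w^2\big(1-|d\log w|_g^2\big).
\]
Then $Q_{2\gamma}\geq1$ forces $I\geq1$. The expansion of $I$ at infinity contains $J$, and the radial solutions of lower order, composed with $w$, are supersolutions. This gives Theorem \ref{thm.2}. When $Q_{2\gamma}\equiv1$, an integral identity turns these inequalities into equalities.

Several other ingredients have known sources. Powers of $U$ serve as defining functions in \cite{CG,CC}; see also \cite{Zh} for comparison theorems between scattering operators. Comparing a gradient with that of a one-dimensional model goes back to Kr\"oger \cite{Kr} and Bakry--Qian \cite{BQ}. A continuity argument along a segment of supersolutions was used for the Paneitz operator by Gursky--Malchiodi \cite{GM}. Pairing a pointwise gradient bound with a Pohozaev identity is the idea of Weinberger \cite{We}.

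Section 2 sets up the scattering problem on the cone. Section 3 contains the gradient estimate and its consequences for the curvatures. In Section 4 we derive the two energy identities and finish the proofs of both theorems.

\section{Geometric Setting}

Until the final proofs we assume:
\begin{itemize}
\item[\textbf{(A1)}] $(M^n,h)$ is closed and connected, $n\geq2$, and $\cR:=\Ric_h-(n-1)h\geq0$.
\item[\textbf{(A2)}] $0<\gamma<\min\{2,\frac n2\}$ and $\gamma\neq1$.
\end{itemize}
We write
\[
a=\frac n2-\gamma,\qquad b=\frac n2+\gamma,\qquad \delta=\min\{2,2\gamma\},\qquad
s=2^{-2\gamma}\frac{\Gamma(-\gamma)\Gamma(b)}{\Gamma(\gamma)\Gamma(a)} .
\]
Note that $s<0$ for $\gamma<1$ and $s>0$ for $1<\gamma<2$. When $\gamma$ is replaced by another order $\alpha$ we write $a_\alpha$, $b_\alpha$, $s_\alpha$, and so on.

\subsection{The hyperbolic cone}
Let $(X,g)$ be the cone above, and put
\[
X_0=[0,\infty)\times M,\qquad t=\cosh r,\qquad x=1/t,\qquad D=x\partial_x .
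\]
The formulae for a warped product give
\begin{equation}\label{eq.cone}
\Ric_g+ng=\cR,\qquad \nabla^2t=t\,g,
\end{equation}
where $\cR$ is pulled back to $X$, so that $\cR(\partial_r,\cdot)=0$. Since $\partial_r=-\sqrt{1-x^2}\,D$, we have
\begin{gather}
|df|_g^2=(1-x^2)(Df)^2+\frac{x^2}{1-x^2}|d_Mf|_h^2,\label{eq.grad}\\
\Delta_g+ab=(D-a)(D-b)-x^2(D^2+D)+\frac{x^2}{1-x^2}\Delta_h .\label{eq.lap}
\end{gather}
We write $f=\cO(x^\kappa)$ if $f$ and all its derivatives by $D$ and by vector fields on $M$ are $O(x^\kappa)$ as $x\to0$.

\subsection{Scattering operators}
The next proposition is the Poisson problem of \cite{GZ}. We include a proof because of the vertex.

\begin{proposition}\label{prop.poisson}
For $u\in C^\infty(M)$ there is $U\in C^\infty(X)$, depending linearly on $u$, with $\Delta_gU+ab\,U=0$ and the following properties.
\begin{itemize}
\item[(a)] $U$, $\partial_rU$ and $(\sinh r)^{-1}d_MU$ extend continuously to $X_0$, and $r\partial_r^2U$ is bounded near $r=0$.
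\item[(b)] As $x\to0$,
\[
U=x^a\Big[u+x^2u_2+s\,x^{2\gamma}\bar P_{2\gamma}u+\cO(x^{2+\delta})\Big],\qquad
u_2=\frac{a(a+1)u-\Delta_hu}{4(1-\gamma)} .
\]
\end{itemize}
\end{proposition}

\begin{proof}
Write $u=\sum_k \hat u_ke_k$ in an orthonormal basis of eigenfunctions,
\[
-\Delta_he_k=\nu_k(\nu_k+n-1)e_k,\qquad \nu_k\geq0 .
\]
Here $e_0$ is constant, $\nu_0=0$, and $\nu_k\geq1$ for $k\geq1$ by Lichnerowicz's bound $\lambda_1\geq n$. By \eqref{eq.P},
\begin{equation}\label{eq.eig}
P_{2\gamma}e_k=\frac{\Gamma(\nu_k+b)}{\Gamma(\nu_k+a)}\,e_k .
\end{equation}
Put $z=1-x^2=\tanh^2r$. By \eqref{eq.lap}, the function $x^az^{\nu_k/2}f_k(z)e_k$ solves the equation if $f_k$ is a multiple of
\[
{}_2F_1\Big(\frac{\nu_k+a}2,\frac{\nu_k+a+1}2;\ \nu_k+\frac{n+1}2;\ z\Big).
\]
The third parameter exceeds the sum of the first two by $\gamma>0$. So the series converges at $z=1$, and we normalise by $f_k(1)=1$. Its coefficients are positive, hence $|f_k|\leq1$ on the unit disc. Cauchy's estimate gives $(1-z)^l|f_k^{(l)}(z)|\leq l!$ on $[0,1)$. Define
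\[
U=x^a\sum_k\hat u_k\,z^{\nu_k/2}f_k(z)\,e_k .
\]
The $\hat u_k$ decrease rapidly, while $\nu_k$ and the $C^l$ norms of $e_k$ grow polynomially. We may therefore differentiate term by term. This proves (a), because $\nu_k\geq1$ for $k\geq1$. It also shows that $U=\cO(x^a)$ and $x^{-a}U\to u$.

If $(D-a)(D-b)f=\cO(x^\kappa)$ with $\kappa\neq a,b$, then two integrations in $x$ give $f=x^af_a+x^bf_b+\cO(x^\kappa)$ with $f_a,f_b\in C^\infty(M)$. By \eqref{eq.lap} this applies to $U$ with $\kappa=a+2$, and yields $U=x^au+\cO(x^{a+\delta})$. Inserting this in \eqref{eq.lap} again, we get
\[
(D-a)(D-b)(U-x^{a+2}u_2)=\cO(x^{a+2+\delta}).
\]
As $a+2+\delta>b$, we obtain (b) with some smooth coefficient of $x^b$. To identify that coefficient we pair with $e_k$. By the connection formula \cite[15.3.6]{AS} and the duplication formula, the coefficient of $(1-z)^\gamma=x^{2\gamma}$ in $f_k$ is
\[
2^{-2\gamma}\frac{\Gamma(-\gamma)}{\Gamma(\gamma)}\,\frac{\Gamma(\nu_k+b)}{\Gamma(\nu_k+a)} .
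\]
By \eqref{eq.eig} this is the eigenvalue of $s\bar P_{2\gamma}$ on $e_k$.
\end{proof}

We call $U$ the \emph{Poisson solution} of order $\gamma$ with data $u$. For $u=1$ it is
\[
F(t)=t^{-a}f_0(1-t^{-2}),
\]
which is positive on $[1,\infty)$ and analytic in a neighbourhood of that interval.

\begin{lemma}\label{lem.max}
\textup{(a)} Let $Z\in C^2(X)$ be bounded near $r=0$, with $\Delta_gZ+ab\,Z\leq0$. If $x^{-a}Z$ converges uniformly to a nonnegative function as $x\to0$, then $Z\geq0$.

\textup{(b)} If $\gamma<1$, $u\in C^\infty(M)$ and $\bar P_{2\gamma}u\geq0$, then $u\geq0$.
\end{lemma}

\begin{proof}
(a) The quotient $Z/F(t)$ is a supersolution of $\Div(F(t)^2\nabla\,\cdot\,)$. The function
\[
\zeta(r)=\int_r^\infty F(\cosh \rho)^{-2}(\sinh \rho)^{-n}\,d\rho
\]
is a positive solution, and it tends to $+\infty$ as $r\to0$. The maximum principle gives $Z/F(t)+\epsilon\zeta\geq0$ for all $\epsilon>0$.

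(b) Let $c=u(p)$ be the minimum of $u$. By (a), the Poisson solution with data $u-c$ is nonnegative. Its expansion over $p$ gives $s\,(\bar P_{2\gamma}u(p)-c)\geq0$. Since $s<0$, we get $c\geq\bar P_{2\gamma}u(p)\geq0$.
\end{proof}

In particular $U\geq(\min u)F(t)>0$ when $u>0$.

\subsection{The radial solution}
The function $F$ satisfies
\begin{equation}\label{eq.F}
(t^2-1)F''+(n+1)tF'+ab\,F=0 .
\end{equation}
Define
\[
\mu=-\frac{F''}{F'},\qquad G(t)=\int_t^\infty F'(\tau)^2\,d\tau,\qquad
K=\frac{n+1}2F'^2-n\mu G .
\]

\begin{lemma}\label{lem.F}
For $t\geq1$ and $r\geq0$ the following hold.
\begin{itemize}
\item[(a)] $F'<0$ and $\mu>0$.
\item[(b)] $\ell(r)=-\frac{d}{dr}\log F(\cosh r)$ is strictly increasing, and $\ell(0)=0$.
\item[(c)] $\mu_\alpha\geq\mu$ if $0<\alpha<\min\{\gamma,1\}$.
\item[(d)] $K>0$ if $\gamma<\frac12$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By \eqref{eq.F}, $F'(1)<0$ and $\big((t^2-1)^{\frac{n+1}2}F'\big)'<0$ for $t>1$. Hence $\eta:=-F'>0$. Differentiating \eqref{eq.F} gives
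\begin{equation}\label{eq.eta}
(t^2-1)\eta''+(n+3)t\eta'+\Lambda\eta=0,\qquad \Lambda=\Big(\frac n2+1\Big)^2-\gamma^2>0 .
\end{equation}
The same argument now gives $\eta'<0$, so $\mu=-\eta'/\eta>0$.

(b) We have $\ell(0)=0$, $\ell'(0)>0$, and $\ell>0$ for $r>0$. Moreover $\ell'=\ell^2-n\ell\coth r+ab$. At a first zero of $\ell'$ we would have $\ell''=n\ell/\sinh^2r>0$, which is impossible.

(c) By \eqref{eq.eta},
\[
\Big((t^2-1)^{\frac{n+3}2}\eta\,\eta_\alpha(\mu_\alpha-\mu)\Big)'=(\gamma^2-\alpha^2)(t^2-1)^{\frac{n+1}2}\eta\,\eta_\alpha\geq0 ,
\]
and we integrate from $t=1$.

(d) By \eqref{eq.eta}, $m=1/\mu$ satisfies $(t^2-1)(m'+1)=(n+3)tm-\Lambda m^2$. In particular $\Lambda m(1)=n+3$. Differentiating, and setting $\theta=m'-\frac2{n+1}$, we find
\[
(t^2-1)\theta'=\big((n+1)t-2\Lambda m\big)\theta-\frac{1-4\gamma^2}{n+1}\,m .
\]
At $t=1$ this gives $(n+5)\theta=-\frac{1-4\gamma^2}{n+1}m<0$. At a first zero of $\theta$ it would give $\theta'<0$. Hence $\theta<0$ everywhere, and
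\[
(mK)'=\frac{n+1}2F'^2(m'-2)+nF'^2=\frac{n+1}2F'^2\,\theta<0 .
\]
By Proposition \ref{prop.poisson}(b), $mK=O(t^{-2a-1})\to0$ as $t\to\infty$. So $mK>0$.
\end{proof}

\section{Positive Fractional Curvature}

Let $v\in C^\infty(M)$ be positive, and let $U$ be the Poisson solution of order $\gamma$ with data $u=v^{-a}$. Wherever $U\leq F(1)$, and in particular for small $x$, we define
\[
w=F^{-1}(U)\geq1,\qquad I=w^2-|dw|_g^2,\qquad E=\nabla^2w-wg .
\]
Since $F'(1)\neq0$, the inverse $F^{-1}$ is smooth up to and slightly beyond $F(1)$. For $v=1$ we have $w=t$, $I=1$ and $E=0$.

\subsection{Preliminary Computation}

\begin{lemma}\label{lem.bochner}
With $\mu$ and $\mu'$ evaluated at $w$, we have
\begin{equation}\label{eq.E}
\tr E=-\mu(I-1),\qquad dI=-2E(\nabla w,\cdot),\qquad \Div E=d\tr E+\cR(\nabla w,\cdot),
\end{equation}
and
\begin{equation}\label{eq.I}
\tfrac12\Delta_gI-\mu\langle dw,dI\rangle-\big(\mu'|dw|^2+\mu w\big)(I-1)=-|E|^2-\cR(\nabla w,\nabla w)\leq0 .
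\end{equation}
\end{lemma}

\begin{proof}
By the equation for $U=F(w)$ and by \eqref{eq.F},
\[
F'\Delta_gw+F''|dw|^2=-ab\,F=(w^2-1)F''+(n+1)wF' .
\]
This is the first identity in \eqref{eq.E}. The second follows by differentiating $I$. The third follows from $\Div\nabla^2w=d\Delta_gw+\Ric_g(\nabla w,\cdot)$ and \eqref{eq.cone}. Taking the divergence of the second identity gives
\[
-\tfrac12\Delta_gI=|E|^2+w\tr E+\langle d\tr E,dw\rangle+\cR(\nabla w,\nabla w).
\]
Substituting the first identity proves \eqref{eq.I}.
\end{proof}

\begin{lemma}\label{lem.exp}
Put $y=x/v$ and $c_\gamma=-4\gamma s/a$, so that $c_\gamma>0$ for $\gamma<1$ and $c_\gamma<0$ for $\gamma>1$. As $x\to0$ we have $w=y^{-1}(1+\cO(x^\delta))$, and the following hold.
\begin{itemize}
\item[(a)] If $\gamma<1$, then $y^{2-2\gamma}I\to c_\gamma(Q_{2\gamma}-1)$ uniformly on $M$.
\item[(b)] If $\gamma<1$ and $Q_{2\gamma}\equiv1$, then $w=vt+\cO(x)$ and
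\[
I-1=\frac{n(1-J)}{2(1-\gamma)}+\cO(x^{2\gamma}).
\]
\item[(c)] If $\gamma>1$, then
\[
I-1=\frac{n(J-1)}{2(\gamma-1)}+c_\gamma(Q_{2\gamma}-1)\,y^{2\gamma-2}+\cO(x^2).
\]
\end{itemize}
The estimates in \textup{(a)} and \textup{(c)} are uniform as $u$ runs through a closed line segment of smooth positive functions.
\end{lemma}

\begin{proof}
Proposition \ref{prop.poisson}(b), applied to $v^{-a}$ and to $1$, gives
\[
U-F(1/y)=y^a\Big[aA\,y^2+s(Q_{2\gamma}-1)y^{2\gamma}+\cO(x^{2+\delta})\Big],
\]
where
\[
A=\frac{(a+1)(v^2-|dv|_h^2-1)+v\Delta_hv}{4(1-\gamma)} .
\]
Write $w=y^{-1}e^\omega$. The derivative of $\log F$ with respect to $\log t$ is $-a+\cO(t^{-\delta})$. Hence $\omega=\big(-\frac1a+\cO(x^\delta)\big)\log\big(U/F(1/y)\big)$, that is,
\begin{equation}\label{eq.omega}
\omega=-\big(1+\cO(x^\delta)\big)\Big(Ay^2+\frac sa(Q_{2\gamma}-1)y^{2\gamma}\Big)+\cO(x^{2+\delta}).
\end{equation}
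In particular $\omega=\cO(x^\delta)$. By \eqref{eq.grad},
\[
1-|d\log w|_g^2=2D\omega-(D\omega)^2+y^2\big(v^2-|dv|_h^2\big)+\cO(x^{2+\delta}),
\]
and therefore
\begin{equation}\label{eq.Iomega}
I=\big(2+\cO(x^\delta)\big)y^{-2}D\omega+v^2-|dv|_h^2+\cO(x^\delta).
\end{equation}
In the three cases, \eqref{eq.omega} reads
\begin{align*}
\text{(a)}\quad&\omega=-\tfrac sa(Q_{2\gamma}-1)y^{2\gamma}+\cO(x^{\min\{2,4\gamma\}}),\\
\text{(b)}\quad&\omega=-Ay^2+\cO(x^{2+2\gamma}),\\
\text{(c)}\quad&\omega=-Ay^2-\tfrac sa(Q_{2\gamma}-1)y^{2\gamma}+\cO(x^4).
\end{align*}
We insert these in \eqref{eq.Iomega} and use
\[
-4A+v^2-|dv|_h^2-1=\frac{n(1-J)}{2(1-\gamma)} .
\]
The uniformity holds because $U$ is linear in $u$.
\end{proof}

\subsection{Gradient Estimate}
For the rest of this section we also assume:
\begin{itemize}
\item[\textbf{(A3)}] $Q_{2\gamma}\geq1$ on $M$. Equivalently, $\bar P_{2\gamma}u\geq u^{b/a}$.
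\end{itemize}
The zero order coefficient in \eqref{eq.I} has no fixed sign. We therefore use only the strong maximum principle, inside a continuity argument.

\begin{proposition}\label{prop.grad}
Assume \textup{(A1)--(A3)}. Then $U\leq F(1)$ and $I\geq1$ on $X$. If $\gamma>1$, then also $J\geq1$ on $M$.
\end{proposition}

\begin{proof}
For $\sigma\in[0,1]$ let $u^\sigma=\frac{1-\sigma}2+\sigma u$. A superscript $\sigma$ will mark the objects built from these data. Since $q=b/a>1$, convexity gives, for $\sigma<1$,
\[
\bar P_{2\gamma}u^\sigma\geq\frac{1-\sigma}2+\sigma u^q>\frac{1-\sigma}{2^q}+\sigma u^q\geq (u^\sigma)^q .
\]
Thus $Q^\sigma_{2\gamma}>1$ for $\sigma<1$. Let $\mathcal S$ be the set of $\sigma\in[0,1)$ such that
\begin{itemize}
\item[(i)] $U^\sigma<F(1)$ and $I^\sigma>1$ on $X_0$;
\item[(ii)] $J^\sigma>1$ on $M$, in case $\gamma>1$.
\end{itemize}
By Proposition \ref{prop.poisson}(a), $U^\sigma$ and $|dU^\sigma|_g^2$ are jointly continuous on $[0,1]\times X_0$. So is $I^\sigma$, wherever it is defined. We show that $\mathcal S=[0,1)$. The proposition then follows on letting $\sigma\to1$.

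\emph{$\mathcal S$ contains $0$.} Here $U^0=\frac12F(\cosh r)$, so $w^0=\cosh\rho(r)$ with $\rho(r)>r$. Taking logarithmic derivatives gives $\ell(\rho)\rho'=\ell(r)$. By Lemma \ref{lem.F}(b), $0\leq\rho'<1$. Hence
\[
I^0-1=(1-\rho'^2)\sinh^2\rho>0 .
\]
Also $J^0=2^{2/a}>1$.

\emph{$\mathcal S$ is open.} Let $\sigma_0\in\mathcal S$. By Lemma \ref{lem.exp}(a) if $\gamma<1$, and by Lemma \ref{lem.exp}(c) and (ii) if $\gamma>1$, there is $R$ such that (i) holds on $\{r\geq R\}$ for all $\sigma$ near $\sigma_0$. The remaining conditions are strict inequalities between continuous functions on compact sets.

\emph{$\mathcal S$ is closed in $[0,1)$.} Let $\sigma<1$ be a limit of points of $\mathcal S$. Then $U^\sigma\leq F(1)$ and $j:=I^\sigma-1\geq0$ on $X_0$. If $\gamma>1$, then also $J^\sigma\geq1$.

Suppose that $\gamma>1$ and $J^\sigma(p)=1$ for some $p\in M$. Since $\gamma<2$, Lemma \ref{lem.exp}(c) shows that along the ray over $p$
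\[
y^{2-2\gamma}j\longrightarrow c_\gamma\big(Q^\sigma_{2\gamma}(p)-1\big)<0 .
\]
This contradicts $j\geq0$, so (ii) holds.

For either range of $\gamma$, Lemma \ref{lem.exp} now gives $j>0$ for large $r$. By \eqref{eq.I}, $j$ is a nonnegative supersolution of a linear elliptic equation with locally bounded coefficients. The strong maximum principle gives $j>0$ on $X$.

It remains to treat $r=0$. On $\{r\leq1\}$ the coefficients in \eqref{eq.I} are bounded. As $j\geq0$, we have $\mathcal Lj\leq0$ there, where $\mathcal L=\Delta_g+\langle W,\nabla\,\cdot\,\rangle-C$ for a constant $C>0$ and a vector field with $|W|\leq C$. If $r_0$ is small and $0<r\leq r_0$, then
\[
\mathcal L(1+r)\geq\frac nr-3C>0,\qquad
\mathcal L\big(r^{-1/2}\big)\leq\Big(\frac34-\frac n2+\frac{Cr}2\Big)r^{-5/2}<0 .
\]
Choose $c>0$ with $j\geq c(1+r)$ on $\{r=r_0\}$. The maximum principle gives $j+\epsilon r^{-1/2}\geq c(1+r)$ on $\{0<r\leq r_0\}$ for every $\epsilon>0$. Hence $j\geq c$ at $r=0$. So $I^\sigma>1$ on $X_0$. This implies $w^\sigma>1$, that is, $U^\sigma<F(1)$. Thus $\sigma\in\mathcal S$.
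\end{proof}

\subsection{Test Functions}
By Proposition \ref{prop.grad}, $w$ is defined on all of $X$. Our test functions are the radial solutions of lower order composed with $w$.

\begin{lemma}\label{lem.test}
Assume \textup{(A1)--(A3)}, and let $0<\alpha<\min\{\gamma,1\}$. Then
\[
(\Delta_g+a_\alpha b_\alpha)F_\alpha(w)=F_\alpha'(w)\big(\mu_\alpha(w)-\mu(w)\big)(I-1)\leq0 .
\]
\end{lemma}

\begin{proof}
We have $\Delta_gw=(n+1)w-\mu(w)(I-1)$ and $|dw|^2=w^2-1-(I-1)$. The identity then follows from the chain rule and equation \eqref{eq.F} for $F_\alpha$. The sign comes from Lemma \ref{lem.F}(a),(c) and Proposition \ref{prop.grad}.
\end{proof}

\subsection{Scattering}

\begin{proposition}\label{prop.scat}
Assume \textup{(A1)--(A3)}.
\begin{itemize}
\item[(a)] If $0<\alpha<\min\{\gamma,1\}$, then $Q_{2\alpha}\geq1$ and $Q_{-2\alpha}\leq1$.
\item[(b)] If $\gamma<1$ and $Q_{2\gamma}\equiv1$, then $J\leq1$.
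\end{itemize}
\end{proposition}

\begin{proof}
(a) Let $U_\alpha$ be the Poisson solution of order $\alpha$ with data $v^{-a_\alpha}$. Proposition \ref{prop.poisson}(b) and $w=y^{-1}(1+\cO(x^\delta))$ give
\[
F_\alpha(w)-U_\alpha=y^{a_\alpha}\Big[s_\alpha(1-Q_{2\alpha})y^{2\alpha}+O(x^\delta)\Big].
\]
The left side is nonnegative by Lemma \ref{lem.test} and Lemma \ref{lem.max}(a). Since $2\alpha<\delta$ and $s_\alpha<0$, we get $Q_{2\alpha}\geq1$.

By \eqref{eq.P}, $\bar P_{-2\alpha}$ is the inverse of $\bar P_{2\alpha}$. Hence
\[
\bar P_{2\alpha}\big(v^{-a_\alpha}(1-Q_{-2\alpha})\big)=v^{-b_\alpha}(Q_{2\alpha}-1)\geq0 ,
\]
and Lemma \ref{lem.max}(b) gives $Q_{-2\alpha}\leq1$.

(b) This follows from $I\geq1$ and Lemma \ref{lem.exp}(b).
\end{proof}

\section{Energy Identities}

In this section we strengthen (A3) to
\begin{itemize}
\item[\textbf{(A4)}] $Q_{2\gamma}\equiv1$ on $M$.
\end{itemize}
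The first identity lives on $M$ and will be used for $\gamma\geq\frac12$. It holds because the product of the operators of orders $2\gamma$ and $2-2\gamma$ is local.

\begin{proposition}\label{prop.en1}
Assume \textup{(A1), (A2)} and \textup{(A4)}. Then
\[
\int_Mv^{-n-1}\big(Q_{2-2\gamma}-J\big)\,\dv_h=0 .
\]
\end{proposition}

\begin{proof}
For the order $1-\gamma$, the pair $(a,b)$ is replaced by $(b-1,a+1)$. By \eqref{eq.P}, the eigenvalue of $P_{2\gamma}P_{2-2\gamma}$ on $e_k$ is
\[
(\nu_k+a)(\nu_k+b-1)=\nu_k(\nu_k+n-1)+a(b-1).
\]
Hence $\bar P_{2\gamma}\bar P_{2-2\gamma}=1-\frac1{a(b-1)}\Delta_h$. By self-adjointness,
\begin{align*}
\int_Mv^{-n-1}Q_{2\gamma}Q_{2-2\gamma}\,\dv_h
&=\int_M\bar P_{2\gamma}(v^{-a})\,\bar P_{2-2\gamma}(v^{1-b})\,\dv_h\\
&=\int_Mv^{-n-1}\big(v^2+|dv|_h^2\big)\,\dv_h .
\end{align*}
The last integral equals $\int_Mv^{-n-1}J\,\dv_h$, because
\[
\int_Mv^{-n}\Delta_hv\,\dv_h=n\int_Mv^{-n-1}|dv|_h^2\,\dv_h .\qedhere
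\]
\end{proof}

For $\gamma<\frac12$, Proposition \ref{prop.scat} does not reach the order $1-\gamma$. We use instead an identity on $X$, whose boundary term vanishes in this range.

\begin{proposition}\label{prop.en2}
Assume \textup{(A1), (A2), (A4)} and $\gamma<\frac12$. Then
\[
\int_Xt\,K(w)\,(I-1)\,\dv_g=0 .
\]
\end{proposition}

\begin{proof}
Put $j=I-1$ and $T=E-(\tr E)g$. By \eqref{eq.E} and \eqref{eq.cone},
\begin{gather*}
\Div(T\nabla t)=\cR(\nabla w,\nabla t)+t\tr T=n\mu\,t\,j,\\
T(\nabla w,\nabla t)=-\tfrac12\langle dj,dt\rangle+\mu\,j\,\langle dw,dt\rangle .
\end{gather*}
Consider the vector field
\[
Y=\tfrac12F'(w)^2\,j\,\nabla t-G(w)\,T\nabla t .
\]
Using $G'=-F'^2$, $F'F''=-\mu F'^2$ and $\Delta_gt=(n+1)t$, we obtain
\begin{align*}
\Div Y&=F'^2\Big(-\mu j\langle dw,dt\rangle+\tfrac12\langle dj,dt\rangle+\tfrac{n+1}2\,tj+T(\nabla w,\nabla t)\Big)-n\mu G\,tj\\
&=t\,K(w)\,j .
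\end{align*}
The flux of $Y$ through $\{r\}\times M$ is
\[
(\sinh r)^{n+1}\int_M\Big[\tfrac12F'(w)^2j-G(w)\big(\partial_r^2w-w+\mu j\big)\Big]\dv_h .
\]
As $r\to0$ this is $O(r^n)$, by Proposition \ref{prop.poisson}(a).

As $r\to\infty$, Lemma \ref{lem.exp}(b) gives $j=O(1)$ and $w=vt+\cO(x)$. Since $\partial_r^2t=t$, we have $\partial_r^2w-w=O(x)$. Moreover
\[
\mu(w)=O(x),\qquad F'(w)^2=O(x^{2a+2}),\qquad G(w)=O(x^{2a+1}).
\]
So the flux is $O(x^{2a+1-n})=O(x^{1-2\gamma})$, which tends to $0$.

Finally $tK(w)j\geq0$ by Lemma \ref{lem.F}(d) and Proposition \ref{prop.grad}. The divergence theorem and monotone convergence give the identity.
\end{proof}

We also need the local case of Theorem \ref{thm.1}. This is the classical argument of \cite{Ob2,GS,BV}, which we recall for completeness.

\begin{lemma}\label{lem.obata}
Assume \textup{(A1)}. If $J$ is constant, then either $v$ is constant, or $(M,h)$ is the unit sphere and $v$ is the restriction of an affine function.
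\end{lemma}

\begin{proof}
All derivatives here are those of $h$. Let $H=\nabla^2v-\frac1n(\Delta v)h$. Then
\begin{gather*}
0=\tfrac12dJ=\frac vn\,d(\Delta v+nv)-H(\nabla v,\cdot),\\
\Div H=\frac{n-1}n\,d(\Delta v+nv)+\cR(\nabla v,\cdot).
\end{gather*}
Combining the two gives
\[
\Div\big(v^{1-n}H\nabla v\big)=v^{1-n}\big(|H|^2+\cR(\nabla v,\nabla v)\big).
\]
Integrating over $M$, we get $H=0$. Then $\Delta v+nv=nc$ for a constant $c$, and $\xi=v-c$ satisfies $\nabla^2\xi=-\xi h$. By \cite{Ob1}, a closed connected manifold of dimension $n\geq2$ with a nonzero solution of this equation is the unit sphere. On the sphere the solutions are the linear functions.
\end{proof}

\medskip
\noindent\textbf{Proof of Theorem \ref{thm.1}.}
We have
\[
\int_MQ_{2\gamma}v^{-b}\,\dv_h=\int_M\bar P_{2\gamma}(v^{-a})\,\dv_h=\int_Mv^{-a}\,\dv_h>0 ,
\]
so the constant $Q_{2\gamma}$ is positive. After scaling $v$ we may assume (A4). We claim that $J\equiv1$.
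\begin{itemize}
\item If $0<\gamma<\frac12$, then $K>0$ by Lemma \ref{lem.F}(d) and $I\geq1$ by Proposition \ref{prop.grad}. Proposition \ref{prop.en2} gives $I\equiv1$, and Lemma \ref{lem.exp}(b) gives $J\equiv1$.
\item If $\frac12\leq\gamma<1$, then $Q_{2-2\gamma}\geq1$. This is (A4) when $\gamma=\frac12$, and otherwise it is Proposition \ref{prop.scat}(a) with $\alpha=1-\gamma$. Also $J\leq1$ by Proposition \ref{prop.scat}(b). Proposition \ref{prop.en1} forces $J\equiv1$.
\item If $\gamma=1$, then $J=Q_2\equiv1$.
\item If $1<\gamma<2$, then $Q_{2-2\gamma}\leq1$ by Proposition \ref{prop.scat}(a) with $\alpha=\gamma-1$. Also $J\geq1$ by Proposition \ref{prop.grad}. Again Proposition \ref{prop.en1} forces $J\equiv1$.
\end{itemize}
Lemma \ref{lem.obata} now gives the stated alternative. Part (a) follows because $v^{-2}h$ is a round metric when $v$ is a positive affine function on the sphere. Part (b) follows on taking $v=u^{-1/a}$. \qed

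\medskip
\noindent\textbf{Proof of Theorem \ref{thm.2}.}
Parts (a) and (c) are contained in Proposition \ref{prop.scat}, and part (b) in Proposition \ref{prop.grad}. \qed

\end{document}
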